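\documentclass[12pt,aps,amsmath,amssymb,floatfix,nofootinbib]{revtex4}
\usepackage{amssymb,amsmath}
\newcommand{\CM}{{\mathbb C}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\EM}{{\mathbb E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\adj}{adj}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{On the Spectrum of the Quantum Kicked Rotor at Diophantine Periods.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Quantum Kicked Rotor is shown to be dynamically localized at every Diophantine kicking
period and every rational quasi-momentum, for all kick strengths outside a set of Hausdorff
dimension zero. The kick need not be weak, and no parameter of the free rotation is varied. In
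particular, the original rotor at the golden mean has pure point spectrum and bounded energy at
almost every kick strength. Persistent resonances between distant momenta are excluded by
continuing them in the kick strength down to the free rotor.
\end{abstract}

\maketitle

\subsection{Introduction.}

\subsubsection{Background.}

\noindent The Quantum Kicked Rotor (QKR) was devised \cite{CCIF79} in order to see what is left
of classical chaotic diffusion after quantization. One period of its evolution is described in
$L^2([0,2\pi])$ by
\begin{equation}
\label{kr}
U\;=\;e^{-i\frac\tau2(\hat n+\beta)^2}\;e^{-i\mu V(\theta)}\;,\qquad \hat n=-i\,\frac d{d\theta}\;,
\end{equation}
where $\tau$ is the kicking period, $\beta$ the quasi-momentum, and $\mu$ the kick strength. The
original model has $V=\cos\theta$ and $\beta=0$. At large $\mu$ the classical energy grows
diffusively, while in numerical simulations the quantum growth comes to a halt. This dynamical
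localization was explained in \cite{FGP82} by an analogy with the Anderson model, in which the
phases $\phi_n=\frac\tau2(n+\beta)^2$ take the place of a random potential.

The arithmetic of $\tau$ is decisive. Rational values of $\tau/2\pi$ give rise to resonances
with band spectra \cite{IS80}. Guarneri \cite{Gu09} proved that primitive resonances have no
flat bands. By an argument of Casati and Guarneri \cite{CG84}, continuous spectrum then survives
at irrationals that are very close to rationals. Localization is expected at badly approximable
values, such as the golden mean. De Bi\`evre and Forni \cite[Sect.~3.1]{DBF98} singled out, as
the main open problem on the QKR, that of proving localization for a quadratic irrational and a
large kick strength.

Bourgain \cite{Bo02} proved localization at small $\mu$, after discarding a set of parameters of
the free rotation that has no arithmetic description; see also \cite{SY19}. Shi and Wen
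\cite{SW26} recently reached all couplings in the nearest-neighbour tangent model suggested in
\cite{FGP82}, for almost every frequency and phase. In these works, as in \cite{BG00}, the
frequency is varied in order to remove double resonances, that is, near coincidences between the
eigenvalues of two distant boxes. For large analytic quasi-periodic potentials the frequency can
be fixed, provided that the phase is varied \cite{El97,CSZ26}. Results in which both are fixed
rely on special features of the potential, as in the case of the almost Mathieu operator
\cite{Ji99}.

Once $\tau$ and $\beta$ are prescribed, $\mu$ is the only parameter left, and it is a poor source
of randomness. Distant levels move with $\mu$ at comparable speeds, and no local argument
prevents two of them from moving together. A global argument is given in this paper. It answers
the question of \cite{DBF98} for all kick strengths outside a set of dimension zero.

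\subsubsection{Statement of Results.}

\noindent Throughout, $V$ is real analytic and $2\pi$-periodic, with $|V|\leq1$. Operators are
written as matrices on $\ell^2(\ZM)$ in the basis $\delta_n$ of eigenvectors of $\hat n$. The
arithmetic hypothesis is that, for some $c_*>0$ and $A\geq1$,
\begin{equation}
\label{dio}
\begin{split}
|e^{ik\tau}-1|&\geq c_*|k|^{-A}\qquad\quad\;\;\mbox{for integers } k\neq0\;,\\
|e^{i\phi_m}-e^{i\phi_n}|&\geq c_*(|m|+|n|)^{-A}\quad\mbox{whenever } |m+\beta|\neq|n+\beta|\;.
\end{split}
\end{equation}
The first line says that $\tau/2\pi$ is Diophantine. If $\beta=p/q$ is rational, it implies the
second line (with a larger $A$), because $2q(\phi_m-\phi_n)=\tau(m-n)(qm+qn+2p)$. Thus
(\ref{dio}) holds for $\beta=0$ whenever $\tau/2\pi$ is an algebraic irrational, and also for
$\tau=1$ \cite{Ma53}.

\begin{theo}
\label{loc}
Let $\tau,\beta$ satisfy (\ref{dio}). There is a set ${\mathcal E}\subset\RM$ of Hausdorff
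dimension zero such that, for every $\mu\notin{\mathcal E}$, there are $\gamma_1>0$ and $n_0$ with
\begin{equation}
\label{dl}
\sup_{k\in\ZM}\;|U^k(n,m)|\;\leq\;2e^{-\gamma_1|n|}\qquad\mbox{whenever}\quad
|n|\geq\max\{n_0,4|m|\}\;.
\end{equation}
Hence $U$ has an orthonormal basis of eigenvectors which decay exponentially in momentum, and
$\sup_k\|U^k\|_{H^s\to H^s}<\infty$ for every $s\geq0$. In particular, every state of finite
energy has bounded energy at all times.
\end{theo}

It is not claimed that $\mathcal E$ is empty; exceptional parameters are a common feature of
dense point spectra \cite{DMS94}. No estimate of the localization length is obtained.

For $I\subset\ZM$ let $V_I$ be the compression of $V$ to $\ell^2(I)$, and let
$U_I=\mbox{diag}(e^{-i\phi_n})\,e^{-i\mu V_I}$. A {\it pair of length} $\ell$ consists of two
intervals $I,I'\subset\ZM$ of $\ell$ sites each. It is {\it separated} if $|m+\beta|\neq|n+\beta|$
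for all $m\in I$, $n\in I'$. With $\sigma>0$ the small exponent provided by Lemma \ref{weyl}
below, the pair is {\it coupled} at $\mu$ if
$$
\dist(\spec U_I,\;\spec U_{I'})\;\leq\;2\exp(-\ell^{\sigma})\;.
$$
The main step towards Theorem \ref{loc} is:

\begin{theo}
\label{sep}
Let $\tau,\beta$ satisfy (\ref{dio}), and let $\mu_0,a>0$. If $N$ is sufficiently large, then
every separated pair in $[-N,N]$ of length $\ell\in[N^a,N]$ is coupled only on a set of
$\mu\in[0,\mu_0]$ of measure less than $\exp(-(\log N)^{3/2})$.
\end{theo}

The idea of the proof is as follows. On the Riemann surface of the pairs $(z,z')$ of eigenvalues
of the two boxes, $-\log|z-z'|$ is superharmonic. A near coincidence therefore propagates to
$\mu=0$, where (\ref{dio}) forbids it, unless it is diluted over the $\ell^2$ sheets. Decay of
the eigenvectors keeps it on a few sheets, as long as no further resonance appears. When one does
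appear, the argument is restarted from a smaller pair, and a counting argument bounds the number
of restarts. The mechanism is akin to the quasi-analyticity of rapid limits of rational functions
\cite{Be34}.

Some ingredients have known antecedents. Lemma \ref{ball} uses Herman's subharmonicity trick
\cite{He83}; like the proof in \cite{Gu09}, it reduces matters by analytic continuation to the
invertibility of a corner block. Separate estimation of cofactors and determinants goes back to
\cite{Ji99}. The real-variable part of Lemma \ref{weyl} is the argument of \cite{SW26}, where
transversality of eigenvalue branches is also used, as it is in Lemma \ref{few}. Semi-algebraic
sets are used in the manner of \cite{BG00}.

\subsection{Proof of Thm.~\ref{loc}.}

\noindent This section sets up the finite-volume estimates, and then deduces Theorem \ref{loc}
from Theorem \ref{sep}. Since $V$ may be replaced by $-V$, it is enough to consider
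$\mu\in[0,\mu_0]$, with $\mu_0\geq1$ fixed. Constants $C,c>0$ may depend on $\tau,\beta,V,\mu_0$.
An interval is {\it long} if its length exceeds such a constant.

\subsubsection{Absence of Ballistic Motion.}

\noindent It is convenient to allow the phases $\frac\tau2n^2+yn+x$, with $(x,y)$ in the torus.
The operator (\ref{kr}) has $y=\tau\beta$. Translation by one site acts on $(x,y)$ as the skew
shift $(x,y)\mapsto(x+y+\tau/2,\,y+\tau)$, which is uniquely ergodic \cite{Fu61}. The average
over $(x,y)$ is denoted $\EM$. Bounded measurable families $F(x,y)$ that are covariant under
translation form a finite von Neumann algebra, with faithful trace $\tr F=\EM\,F(0,0)$. The
ordinary trace is denoted $\Tr$.

Choose $\varrho\in(0,1]$ so that the Fourier coefficients of $V$ are $O(e^{-4\varrho|k|})$. For
$|\eta|\leq2\varrho$ one has $\|e^{\eta\hat n}V_Ie^{-\eta\hat n}-V_I\|\leq C|\eta|$. Hence, for
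bounded real $\mu$ and $k\geq1$,
\begin{equation}
\label{ct}
\|e^{\eta\hat n}U_I^ke^{-\eta\hat n}\|\leq e^{C|\eta|k}\;,\qquad
|U_I^k(m,n)|\leq e^{Ck-2\varrho|m-n|}\;.
\end{equation}
If $I\subset\Lambda$ are intervals ($\Lambda=\ZM$ is allowed), the {\it cuts} of $I$ are the half-integers
$\xi$, two at most, which separate $I$ from $\Lambda\setminus I$. By Duhamel's formula and
(\ref{ct}), the operator $\Gamma=U_\Lambda-U_I\oplus U_{\Lambda\setminus I}$ satisfies
\begin{equation}
\label{glue}
|\Gamma(m,n)|\;\leq\;C\sum_\xi e^{-\varrho(|m-\xi|+|n-\xi|)}\;.
\end{equation}

\begin{lemma}
\label{ball}
For every $\mu$ and every bounded continuous $g$,
$\;\EM\sum_ng(n/T)|U^T(n,0)|^2\to g(0)$ as $T\to\infty$.
\end{lemma}
{\it Proof:} let $\chi$ be the projection on $n<0$, and let $M_T=\chi U^{-T}(1-\chi)U^T\chi$. This
is a trace class operator on the range of $\chi$, with $0\leq M_T\leq1$. We first show that
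\begin{equation}
\label{echo}
\EM\log\det(1-M_T)\;\geq\;T\log\det(1-M_1)\;\geq\;-CT\;.
\end{equation}
Let $\Lambda=[-R,R-1]$. In the $R$-th exterior power of $\ell^2(\Lambda)$, the free rotation
multiplies the basis vector labelled by $S\subset\Lambda$ by $\exp(-iy\sum_{n\in S}n)$, times a
phase independent of $y$. The sum is least for $S=[-R,-1]$, and only then. By the Cauchy--Binet
formula, $\det(\chi U_\Lambda^T\chi)$ is therefore a unimodular factor times a polynomial in
$e^{-iy}$, whose constant term has modulus $|\det(\chi e^{-i\mu V_\Lambda}\chi)|^T$. Jensen's
formula gives
$$
\EM\log|\det(\chi U_\Lambda^T\chi)|^2\;\geq\;T\log|\det(\chi e^{-i\mu V_\Lambda}\chi)|^2\;.
$$
As $R\to\infty$, $(1-\chi)U_\Lambda^T\chi\to(1-\chi)U^T\chi$ in Hilbert--Schmidt norm, by
(\ref{ct}) and (\ref{glue}). So $|\det(\chi U_\Lambda^T\chi)|^2\to\det(1-M_T)$. The logarithms
are nonpositive, and Fatou's lemma yields the first inequality in (\ref{echo}). Next,
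$1-M_1=|\chi e^{-i\mu V}\chi|^2$. Splitting $V$ into its positive and nonpositive frequencies
writes $\chi e^{-i\mu V}\chi$ as a product of two invertible triangular Toeplitz operators. Hence
$\det(1-M_1)>0$, and (\ref{echo}) is proven.

One has $U^{-T}\hat nU^T=\hat n+Tv_T$, where $v_T=-\frac\mu T\sum_{k=0}^{T-1}U^{-k}V'(\theta)U^k$.
By the mean ergodic theorem in $L^2(\tr)$, the bounded sequence $v_T$ converges to a covariant
self-adjoint $v$, and $\tr v=0$. It follows that $U^{-T}\hat nU^T/T\to v$ in the strong resolvent
sense, on the space of square integrable $\ell^2(\ZM)$-valued functions of $(x,y)$. It remains to
show that $v=0$.

Otherwise the spectral projection $P$ of $v$ on $[2b,\infty)$ is nonzero for some $b>0$. Let
$\chi_I$ project on $I=[-\lfloor bT\rfloor,-1]$ and let $P_I=\chi_IP\chi_I$. Then $0\leq P_I\leq\chi$
and $\EM\Tr P_I=|I|\tr P$. By covariance,
\begin{align*}
\EM\,\|[\chi_I,P]\|_{HS}^2&=2\sum_k\min\{|k|,|I|\}\;\EM|P(k,0)|^2=o(T)\;,\\
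\EM\,\|\chi U^TP\chi_I\|_{HS}^2&\leq|I|\;\EM\,\|1_{\{\hat n<bT\}}U^TP\delta_0\|^2=o(T)\;;
\end{align*}
the last equality follows from the strong resolvent convergence. Hence
$\EM\Tr P_I(1-M_T)=\EM\|\chi U^T\chi_IP\|^2_{HS}=o(T)$. Concavity of the logarithm now gives
$$
\EM\log\det(1-M_T)\;\leq\;\EM\Tr P_I\log(1-M_T)\;\leq\;|I|\tr P\;\log\frac{o(T)}{|I|\tr P}\;,
$$
which contradicts (\ref{echo}) for large $T$. $\Box$

\subsubsection{Determinants and Eigenvectors.}

\noindent Let $p_I(z)=\det(z-U_I)$. The estimates in this subsection are uniform in $(x,y)$ and in
the position of $I$.

\begin{lemma}
\label{cof}
There is $\eta_0>0$ such that to each $\mu\in[0,\mu_0]$ there corresponds
$\eta\in[\eta_0,\varrho/2]$ for which, if $I$ is long and $|z|=1$,
$$
|\adj(z-U_I)(m,n)|\;\leq\;\exp\left(-\eta|m-n|+\eta|I|/40\right)\;.
$$
\end{lemma}
{\it Proof:} fix $\mu$, let $\eta=100/T$, and let $U_\pm=e^{\pm\eta\hat n}Ue^{\mp\eta\hat n}$. These
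operators are covariant, and $\tr|U_\pm^T|^2=\EM\sum_ne^{\pm2\eta n}|U^T(n,0)|^2$. This tends to
$1$ as $T\to\infty$, by Lemma \ref{ball}; uniform integrability is given by (\ref{ct}) with
$2\eta$. The Fuglede--Kadison determinant $\Delta(F)=\exp\tr\log|F|$ is multiplicative
\cite{FK52,HS07}, and $\Delta(F)\leq(\tr|F|^2)^{1/2}$ by concavity. Because of the average over
$x$, $\Delta(z-U_\pm)$ is the same for all $|z|=1$. Taking the product over the $T$-th roots of
unity, one finds for large $T$
$$
\Delta(z-U_\pm)^T\;=\;\Delta(1-U_\pm^T)\;\leq\;1+(\tr|U_\pm^T|^2)^{1/2}\;\leq\;e\;.
$$
Fix such a $T$, with $\eta\leq\varrho/2$. Then $\log\Delta(z-U_\pm)\leq\eta/100$, so for some
$\epsilon_0>0$
\begin{equation}
\label{reg}
\tfrac12\tr\log\left(|z-U_\pm|^2+\epsilon_0^2\right)\;<\;\eta/50\;.
\end{equation}
This persists in a neighbourhood of $\mu$, and finitely many such neighbourhoods cover
$[0,\mu_0]$.

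Let $F_I=z-e^{\pm\eta\hat n}U_Ie^{\mp\eta\hat n}$. For a polynomial $f$, (\ref{ct}) and
(\ref{glue}) show that the diagonal entries of $f(F_I^*F_I)$ far from the ends of $I$ are close
to those of $f(|z-U_\pm|^2)$. The latter are the values of a continuous function along an orbit
of the skew shift. By unique ergodicity, $|I|^{-1}\Tr f(F_I^*F_I)\to\tr f(|z-U_\pm|^2)$ uniformly
in all parameters, and this extends to continuous $f$. The norm of $\adj F_I$ is the product of
all singular values of $F_I$ but the least, so (\ref{reg}) gives, for long $I$,
$$
\|\adj F_I\|\;\leq\;\epsilon_0^{-1}\det(F_I^*F_I+\epsilon_0^2)^{1/2}\;\leq\;e^{\eta|I|/40}\;.
$$
Finally $\adj F_I(m,n)=e^{\pm\eta(m-n)}\adj(z-U_I)(m,n)$. $\Box$

\begin{lemma}
\label{weyl}
There is $\sigma\in(0,1/4)$, depending only on $A$, such that for long $I$:\\
(i) if $\mu\in\CM$ is within distance $1/2$ of $[0,\mu_0]$ and $|z|\leq e^{|\Im\mu|}$, then
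$\log|p_I(z)|\leq|I|^{1-3\sigma}+C|I||\Im\mu|$;\\
(ii) if $\mu\in[0,\mu_0]$, $|z|=1$, $s\geq1$ and $\dist(z,\spec U_I)\geq e^{-s}$, then
$\log|p_I(z)|\geq-s|I|^{1-3\sigma}$.
\end{lemma}
{\it Proof:} first let $\mu$ be real, $|\mu|\leq\mu_0+2$. By covariance,
$U^k(n,n)=e^{-ik(\tau n^2/2+yn+x)}f_k(y+n\tau)$, where $f_k(y)$ is $U^k(0,0)$ at $x=0$. Since
$\partial_yU=-i\hat nU$ and $\|\hat nU^j\delta_0\|\leq Cj$, one has $|f_k'|\leq Ck^2$. So the
Fourier coefficients of $f_k$ have absolute sum at most $Ck^2$. Van der Corput's inequality
\cite{KN74} and (\ref{dio}) give, for $1\leq H\leq|I|$ and all real $\xi$,
$$
\Big|\,|I|^{-1}\sum_{n\in I}e^{-ik\tau n^2/2+i\xi n}\Big|^2\;\leq\;C/H+C(kH)^A/|I|\;.
$$
By (\ref{ct}) and (\ref{glue}), $\Tr U_I^k$ differs from $\sum_{n\in I}U^k(n,n)$ by $O(k)$. With
$H\approx|I|^{1/(A+1)}$ it follows that $|\Tr U_I^k|\leq Ck^{A+2}|I|^{1-1/(2A+2)}$. By the
Erd\H{o}s--Tur\'an inequality \cite{KN74}, the eigenvalues of $U_I$ have discrepancy at most
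$|I|^{-4\sigma}$ on the circle, for a suitable $\sigma$.

For $|z|=1$ and $0<h\leq1$, the function $\max\{\log|z-\cdot|,\log h\}$ on the circle has variation
$2\log(2/h)$, and its mean lies in $[0,Ch]$. Koksma's inequality \cite{KN74} with $h=e^{-s}$ gives
(ii). With $h=1/|I|$ it gives (i) for real $\mu$ and $|z|=1$.

For complex $\mu$ and $|z|=1$, use the half-disc of radius $1$ centred at $\Re\mu$. There
$\log|p_I|\leq C|I|$, and the semicircle has harmonic measure at most $C|\Im\mu|$ at $\mu$. The
bound extends to $|z|\leq e^{|\Im\mu|}$ because $p_I$ has degree $|I|$ in $z$. $\Box$

\medskip
Let $\mu\in[0,\mu_0]$, $|z|=1$, and $\kappa=\eta_0/40$. An interval $I$ is {\it good} at $z$ if
$|p_I(z)|\geq e^{-\kappa|I|}$. It is {\it resonant} at $z$ if
$\dist(z,\spec U_I)\leq\exp(-|I|^\sigma)$. By Lemma \ref{weyl}(ii), a long interval which is not
resonant is good. Two intervals of equal length which are resonant at the same $z$ are coupled.
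A {\it block around} $n\in\Lambda$ is an interval $I\subset\Lambda$ containing $n$, whose cuts are
at distance at least $|I|/4$ from $n$. Such blocks exist with every length up to $|\Lambda|$.

\begin{lemma}
\label{poi}
Let $\psi$ be a normalized eigenvector of $U_\Lambda$ with eigenvalue $z_1$, and let $I$ be a long
block around $n$ which is good at $z$. Then, with $\gamma=\eta_0/10$,
$$
|\psi(n)|\;\leq\;e^{-\gamma|I|}\sum_m\omega(m)|\psi(m)|\;+\;e^{|I|/2}|z-z_1|\;,
$$
where $\omega\geq0$ depends only on $I$ and $\Lambda$, and $\sum_m\omega(m)\leq1$.
\end{lemma}
{\it Proof:} on $I$ one has $(z-U_I)\psi=\Gamma\psi+(z-z_1)\psi$. By Lemma \ref{cof},
$|(z-U_I)^{-1}(n,m)|\leq e^{-\eta|n-m|+\eta|I|/20}$. By (\ref{glue}) and $\eta\leq\varrho/2$, the
contribution of $\Gamma\psi$ to $\psi(n)$ is at most
$Ce^{-\eta|I|/5}\sum_\xi\sum_me^{-\varrho|m-\xi|}|\psi(m)|$. The other contribution is at most
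$|I|e^{\eta|I|/20}|z-z_1|$. $\Box$

\medskip
When a large scale $N$ is under consideration, we write $L=\log N$ and $B_0=4/\sigma$. A
{\it peak} of a normalized eigenvector is a site where $|\psi(n)|\geq1/N$. For
$\Lambda\subset[-N,N]$, the peaks carry at least one half of the mass. Lemmata \ref{weyl} and
\ref{poi} have the following consequences, for $\Lambda,\Lambda'\subset[-N,N]$, $|z|=1$, and
$L^{B_0}\leq t\leq\min\{|\Lambda|,|\Lambda'|\}$.
\begin{itemize}
\item[(P1)] If $U_\Lambda\psi=z_1\psi$ and $|z-z_1|\leq e^{-t}$, then no block of length $t$ around
a peak of $\psi$ is good at $z$. So all such blocks are resonant at $z$.
\item[(P2)] If no interval of length $t$ in $\Lambda$ is resonant at $z$, then
$\dist(z,\spec U_\Lambda)>e^{-t}$, and so $\log|p_\Lambda(z)|\geq-t|\Lambda|^{1-3\sigma}$.
\item[(P3)] If $\dist(\spec U_\Lambda,\spec U_{\Lambda'})\leq e^{-t}$, then there is a coupled pair
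$I\subset\Lambda$, $I'\subset\Lambda'$ of length $t$.
\end{itemize}

\subsubsection{Conclusion of the Proof.}

\begin{lemma}
\label{sa}
Let $I,I'\subset[-R,R]$ be a pair of long intervals of length $t$, with $y$ left variable. There
is a set $\mathcal S$ of points $(y,\mu)$, $\mu\in[0,\mu_0]$, with the following properties,
where $C_0$ is an absolute constant.\\
(i) $\mathcal S$ contains all points where the pair is coupled, and on $\mathcal S$ the two spectra
are at distance at most $\exp(-t^\sigma/2)$.\\
(ii) Each section of $\mathcal S$ at fixed $y$ consists of at most $R^{C_0}$ intervals.\\
(iii) For any $\zeta>0$, the set of $y$ whose section contains an interval of length $\zeta$
consists of at most $R^{C_0}$ intervals.
\end{lemma}
{\it Proof:} the parameter $x$ plays no role. In $U_I$ and $U_{I'}$ replace the kick by its Taylor
polynomial in $\mu$ of degree $Ct$, with an error below $e^{-t}$ in norm. Let $\mathcal S$ be the
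set where, for some $|z|=1$, both resulting matrices $\tilde U$ satisfy
$9\,\|\adj(z-\tilde U)\|_{HS}^2\geq e^{2t^\sigma}|\det(z-\tilde U)|^2$. Since $U_I$ and $U_{I'}$
are unitary, (i) holds. These are polynomial inequalities of degree at most $R^3$ in
$\Re z,\Im z,\cos y,\sin y,\mu$. By quantifier elimination \cite{BPR96}, a subset of the line or
of the circle that is defined by a first order formula with a bounded number of variables and of
polynomials, all of degree at most $d\geq2$, has at most $d^{O(1)}$ components. This gives (ii)
and (iii). $\Box$

\medskip
Now return to the operator (\ref{kr}) and assume Theorem \ref{sep}. Let ${\mathcal E}_N$ be the
union of the sections at $y=\tau\beta$ of the sets $\mathcal S$, over all separated pairs in
$[-N,N]$ with length in $[N/20,N]$. It consists of at most $N^C$ intervals. By (P3), at each
$\mu\in{\mathcal E}_N$ some separated pair of length $\lceil N^{\sigma/2}\rceil$ is coupled. Theorem
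\ref{sep} gives $\mes{\mathcal E}_N\leq9N^2\exp(-L^{3/2})$. Hence
$\sum_NN^C(\mes{\mathcal E}_N)^d<\infty$ for every $d>0$, and $\limsup{\mathcal E}_N$ has
Hausdorff dimension zero. The set $\mathcal E$ is the union of these sets over integer $\mu_0$ and
both signs of $\mu$.

Let $\mu\in[0,\mu_0]\setminus{\mathcal E}$, let $|n|$ be large, and let $|m|\leq|n|/4$. The
intervals of length $\ell=\lceil|n|/8\rceil$ centred at $m$ and at $n$ form a separated pair in
$[-N,N]$, $N=2|n|$, and so they are not coupled. Let $\Lambda$ be any much larger box and let
$\{\psi_j\}$ be an orthonormal eigenbasis of $U_\Lambda$. At each eigenvalue, one of the two
intervals is not resonant, and Lemma \ref{poi} applies to it with $z=z_1$. Since
$\sum_j|\psi_j(m')\psi_j(n')|\leq1$ for all $m',n'$,
$$
|U_\Lambda^k(n,m)|\;\leq\;\sum_j|\psi_j(m)\psi_j(n)|\;\leq\;2e^{-\gamma\ell}\;.
$$
Letting $\Lambda\uparrow\ZM$ proves (\ref{dl}), with $\gamma_1=\gamma/8$.

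Let $P_0$ project on $n=0$ and $P_j$ on $2^{j-1}\leq|n|<2^j$. Then $\|P_jU^kP_l\|\leq1$ always,
and $\|P_jU^kP_l\|\leq C2^j\exp(-\gamma_12^{j-1})$ for $j\geq l+3$, where $C$ now depends on
$\mu$. For $s>0$ this gives $2^{s(j-l)}\|P_jU^kP_l\|\leq C_s2^{-s|j-l|}$, and Schur's test bounds
$U^k$ on $H^s$. The orbits of the vectors $\delta_m$ are thus precompact, so the spectrum is pure
point. Each eigenprojection is a strong limit of averages of $\bar z^kU^k$, so its columns obey
(\ref{dl}). Orthonormalizing them yields the required basis. $\Box$

\subsection{Proof of Thm.~\ref{sep}.}

\noindent Here $N$ is large, $L=\log N$, and all pairs lie in $[-N,N]$. Note that $t\geq L^{B_0}$
means $t^\sigma\geq L^4$. Let $B_1=3A+2$.

\subsubsection{Small Kick Strength.}

\begin{lemma}
\label{zero}
A separated pair of length $t\geq L^{B_0}$ is coupled only on a set of $\mu\in[0,t^{-B_1}]$ of
measure less than $e^{-L^2}$.
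\end{lemma}
{\it Proof:} for distinct sites $l,m,n$ of one interval,
$$
(m-n)\phi_l+(n-l)\phi_m+(l-m)\phi_n\;=\;-\tfrac\tau2(l-m)(m-n)(n-l)
$$
is $\tau$ times a nonzero integer of modulus at most $t^3$. By (\ref{dio}), the three points
$e^{-i\phi_l},e^{-i\phi_m},e^{-i\phi_n}$ form a set of diameter at least $ct^{-3A-1}$. Let
$r=t^{-B_1}$, and draw the open discs of radius $4r$ centred at $e^{-i\phi_n}$, one for each site
$n$ of the pair. A component of their union contains at most four discs. Otherwise five discs
would have a connected union, and three of them would come from the same interval.

For complex $|\mu|\leq2r$, all eigenvalues of $U_I$ and $U_{I'}$ are within $3r$ of the centres.
For each component let $F(\mu)=\prod(z-z')$, where $z$ and $z'$ run over the eigenvalues of $U_I$
and of $U_{I'}$ in that component. There are at most four factors. The function $F$ is
holomorphic, $|F|\leq1$, and $|F(0)|\geq e^{-CL}$ by (\ref{dio}). If the pair is coupled at
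$\mu\in[0,r]$, then $|F(\mu)|\leq2e^{-L^4}$ for some component. By Cartan's estimate \cite{Le96},
a holomorphic function on $|\mu|\leq2r$ with $|F|\leq1$ and $|F(0)|\geq e^{-M}$ satisfies
$\mes\{\mu\in[0,r]:|F|\leq e^{-s}\}\leq Cre^{-cs/M}$. The total measure is therefore at most
$Ce^{-cL^3}$. $\Box$

\subsubsection{Averaging on a Branched Covering.}

\noindent Let $X$ be a Riemann surface, possibly disconnected, and let $\Pi:X\to\CM$ be a proper
holomorphic map with finite fibres. Let $\lambda$ be the lift to $\Pi^{-1}\RM$ of Lebesgue measure
on the real axis. The constants in the next lemma are absolute; in particular they do not depend on
the number of sheets.

\begin{lemma}
\label{avg}
Let $J$ be a real interval of length $r$ and $D$ the concentric open disc of radius $2r$. There is a
symmetric, positivity preserving operator $Q$ on $L^2(\Pi^{-1}D,\lambda)$ such that, whenever
$h\geq0$ is continuous and superharmonic near $\Pi^{-1}\bar D$:\\
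(i) $Qh\leq h$;\\
(ii) $Q1_{\Pi^{-1}J'}\geq c_0>0$ on $\Pi^{-1}J$, if $J'$ is an interval that meets $J$ and has
length in $[r/2,r]$;\\
(iii) if $\Pi$ is injective on $S\subset\Pi^{-1}J$, $\lambda(S)>0$, and $h\geq1$ on $S$, then
$$
h\;\geq\;\frac{c\,r}{\lambda(S)\log(2r/\lambda(S))}\;Q1_S\;.
$$
\end{lemma}
{\it Proof:} let $q=\epsilon_1/r$, with $\epsilon_1$ a small absolute constant. Define $Qf$ as the
trace on $\Pi^{-1}\RM$ of the solution $u\in H_0^1(\Pi^{-1}D)$ of
\begin{equation}
\label{weak}
\int\nabla u\cdot\nabla\varphi\;+\;q\int(u-f)\,\varphi\;d\lambda\;=\;0\qquad
\mbox{for all }\varphi\in H^1_0(\Pi^{-1}D)\;.
\end{equation}
The Dirichlet integral is conformally invariant, and integration along lifted vertical segments
gives $\int\varphi^2d\lambda\leq Cr\int|\nabla\varphi|^2$. So $u$ exists and is unique, and $Q$ is
symmetric. Testing with the negative part of $u$ shows that $f\geq0$ implies $u\geq0$. One has
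$\int\nabla h\cdot\nabla\varphi\geq0$ for $\varphi\geq0$, so the choice $f=h$, $\varphi=(u-h)_+$
proves (i).

If $f=f_0\circ\Pi$, then $u=u_0\circ\Pi$, where $u_0$ solves the same problem in $D$. Thus
$u_0=qG(f_0-u_0)$, where $G$ denotes integration along the real diameter against the Dirichlet
Green function of $D$. For $0\leq f_0\leq1$ this gives $0\leq u_0\leq qGf_0\leq C\epsilon_1$. If
$f_0=1_{J'}$, then $qGf_0\geq c\epsilon_1$ on $J$, so $u_0\geq c\epsilon_1-C^2\epsilon_1^2$ there.
This proves (ii).

Let $u$ be the solution with $f=1_S$. Comparison with $f_0=1_{\Pi S}$ shows that
$u\leq m:=Cq\lambda(S)\log(2r/\lambda(S))$. The function $\varphi=(u/m-h)_+$ then vanishes on $S$,
so (\ref{weak}) gives $\int\nabla u\cdot\nabla\varphi\leq0$. Hence $\int|\nabla\varphi|^2\leq0$,
which is (iii). $\Box$

\subsubsection{Propagation of a Resonance.}

\noindent The next lemma says that a coupled pair either can be moved a fixed distance towards
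$\mu=0$, or meets a third resonant interval away from some prescribed sites. It is essential that
$\epsilon$ does not depend on $K$.

\begin{lemma}
\label{prop}
There is $\epsilon\in(0,1)$, and for each integer $K\geq1$ there is $\delta(K)>0$ with
$\mu_0/\delta(K)$ an integer, such that the following holds for large $N$, with
$\delta=\delta(K)$. Let $\Lambda,\Lambda'$ be a pair of length $\ell\leq N$, with
$t:=\lceil\ell^\epsilon\rceil\geq L^{B_0}$. Let $Z\subset\Lambda$ and $Z'\subset\Lambda'$ have at
most $K$ points each. Suppose that the pair is coupled on a subset of $[0,j\delta]$ of measure at
least $\zeta\in[e^{-L^2},1]$, where $j$ is an integer and $1\leq j\leq\mu_0/\delta$. Then one of
the following holds.\\
(a) Some pair $I\subset\Lambda$, $I'\subset\Lambda'$ of length $t$ is coupled on a set of measure
at least $\zeta N^{-8}$, contained in $[0,(j-1)\delta]$ if $j\geq2$, and in $[0,t^{-B_1}]$ if $j=1$.\\
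(b) Possibly after exchanging $(\Lambda,Z)$ with $(\Lambda',Z')$, there are intervals
$I_1,I_2\subset\Lambda$ and $I'\subset\Lambda'$ of length $t$, with $I_1\cap I_2=\emptyset$ and
$\dist(I_1,Z)>t$, such that all three are resonant at a common point $z(\mu)$, for $\mu$ in a
subset of $[0,j\delta]$ of measure at least $\zeta N^{-8}$.
\end{lemma}
{\it Proof:} assume that (b) fails. Let ${\mathcal B}$ be the set of $\mu\in[0,j\delta]$ at which
some triple as in (b) is resonant at a common point. Then $\mes{\mathcal B}\leq2\zeta N^{-5}$. Let
$r=c_1/(K\log\ell)$, where $c_1$ is a small constant to be fixed in Step 2.

\smallskip\noindent
{\it Step 1: the surface and the path.} Let $X$ be the normalization of the analytic curve
$\{(\mu,z,z'):p_\Lambda(z)=p_{\Lambda'}(z')=0\}$, and let $\Pi$ be the projection on $\mu$. The
functions $z,z'$ are holomorphic on $X$, with moduli at most $e^{|\Im\mu|}$. Outside a discrete set
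of $\mu$, the fibre of $\Pi$ is the set of pairs of eigenvalues.

By the pigeonhole principle there are an interval $J_0\subset[0,j\delta]$ of length $r$, sites
$m_0\in\Lambda$, $m_0'\in\Lambda'$, and a Borel set $S\subset X$ as follows. The map $\Pi$ sends
$S$ injectively into $J_0\setminus{\mathcal B}$, and $\lambda(S)\geq\zeta N^{-3}$. On $S$ one has
$|z-z'|\leq2\exp(-\ell^\sigma)$, and there are eigenvectors for $z$ and $z'$ with peaks at $m_0$
and $m_0'$. Add these two sites to $Z$ and $Z'$.

Choose intervals $J_1,\ldots,J_\nu\subset[0,j\delta]$, $\nu\geq1$, so that $J_{i+1}$ meets $J_i$
and has the same length or half of it, and so that $J_\nu$ lies in the interval required in (a).
This can be done with $\nu\leq\delta/r+B_1\log_2t+C$. Let $c_0\leq1$ be as in Lemma \ref{avg}. Fix
$\epsilon\leq\sigma^2/12$ small in terms of $c_0,\sigma,B_1$, and then $\delta$ small in terms of
$c_0,\sigma,c_1/K$, so that
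\begin{equation}
\label{steps}
(c_0/4)^\nu\;\geq\;\ell^{-\sigma/4}\;.
\end{equation}
In particular $\nu\leq L$. Let $Q_i$ be the operator of Lemma \ref{avg} for $J_i$.

\smallskip\noindent
{\it Step 2: a function which detects loss of localization.} Let $s=\lceil t^{1/\sigma}\rceil$ and
$R_i=t+5is$. A point of $X$ over $[0,\mu_0]$ is called {\it $i$-clean} if no interval of length $t$
in $\Lambda$ at distance more than $R_i$ from $Z$ is resonant at $z$, and if the same holds for
$\Lambda',Z',z'$. The points of $S$ are $0$-clean. Indeed, by (P1) the blocks of length $t$ around
$m_0$ and $m_0'$ are resonant at both $z$ and $z'$, so a violation would put $\mu$ in $\mathcal B$.

For each $n\in\Lambda$ with $d=\dist(n,Z)\geq R_i+4s$, define $k$ by
$2^{k+1}\leq d-R_i<2^{k+2}$. Choose a block of length $2^k$ around $n$ which either has its left
end in $2^{k-2}\ZM$ or shares an end with $\Lambda$. These blocks form a family ${\mathcal F}_i$.
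They have length at least $s$ and distance more than $R_i$ from $Z$, and there are at most $CK$ of
each length. Define ${\mathcal F}_i'$ in $\Lambda'$ in the same way. On $X$ put
$$
g_I(z)=|I|^{-3\sigma}+Cr-\frac{\log|p_I(z)|}{|I|}\;,\qquad
h_i=\min\Big\{1,\;\frac1\kappa\sum_{I\in{\mathcal F}_i}g_I(z)
+\frac1\kappa\sum_{I\in{\mathcal F}_i'}g_I(z')\Big\}\;.
$$
By Lemma \ref{weyl}(i), $C$ can be fixed so that every $g_I$ is nonnegative over the
$3r$-neighbourhood of $[0,\mu_0]$. There $h_i$ is continuous, nonnegative and superharmonic. It has
three further properties, for $0\leq i<\nu$ and $\mu\in[0,j\delta]$.

($\alpha$) At an $i$-clean point, (P2) gives $g_I\leq2t|I|^{-3\sigma}+Cr$ for all terms. Hence
$h_i\leq CK(t^{-2}+r\log\ell)\leq c_0/2$, if $c_1$ is small enough and $N$ is large.

($\beta$) Where $h_i<1$, every block of ${\mathcal F}_i$ is good at $z$. By Lemma \ref{poi}, all
peaks of the eigenvectors for $z$ are within $R_i+4s$ of $Z$. The same holds for $z'$. Eigenvectors
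for distinct eigenvalues are orthogonal, and these have half their mass on a fixed set of at most
$(K+1)(2R_\nu+1)$ sites. So almost every real fibre contains at most $M:=s^2L^3$ points with
$h_i<1$.

($\gamma$) If $h_i<1$, $|z-z'|\leq e^{-t}$ and $\mu\notin{\mathcal B}$, then the point is
$(i+1)$-clean. Suppose instead that, say, $I_1\subset\Lambda$ is resonant at $z$ and has distance
more than $R_{i+1}$ from $Z$. Take blocks $I_2\subset\Lambda$ and $I'\subset\Lambda'$ of length
$t$ around peaks of eigenvectors for $z$ and $z'$. Both are resonant at $z$ by (P1), and $I_2$ is
disjoint from $I_1$ by ($\beta$). So $\mu\in{\mathcal B}$.

\smallskip\noindent
{\it Step 3: transport of the resonance.} The function
$$
H=\min\{\ell^\sigma,\;\log(6/|z-z'|)\}
$$
is continuous, nonnegative and superharmonic over the same neighbourhood, and it equals
$\ell^\sigma$ on $S$. Let $f_0=1_S/\lambda(S)$. Since $\log(2r/\lambda(S))\leq2L^2$, Lemma
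\ref{avg}(iii) gives
$$
H\;\geq\;\vartheta\,Q_0f_0\;,\qquad\vartheta:=c\,r\,\ell^\sigma/L^2\;.
$$
Define recursively $f_{i+1}=1_{\Omega_{i+1}}Q_if_i$, where
$$
\Omega_{i+1}\;=\;\Pi^{-1}(J_{i+1}\setminus{\mathcal B})\;\cap\;\{h_i<1\}\;\cap\;
\{\vartheta\,Q_if_i\geq2t\}\;.
$$
If $H\geq\vartheta Q_{i-1}f_{i-1}$, then $H\geq\vartheta f_i$, and Lemma \ref{avg}(i) gives
$H\geq Q_iH\geq\vartheta Q_if_i$. So this inequality holds for all $i<\nu$, and it has two
consequences. First, $Q_if_i\leq\ell^\sigma/\vartheta\leq L^4$. Second, $H\geq2t$ on
$\Omega_{i+1}$, whence $|z-z'|\leq e^{-t}$ there. By ($\gamma$), every $f_i$ is thus carried by
$i$-clean points over $J_i$.

Let $w_i=\int f_i\,d\lambda$, so that $w_0=1$. The symmetry of $Q_i$, Lemma \ref{avg}(i),(ii), and
($\alpha$) give
$$
\int_{\Pi^{-1}J_{i+1}\cap\{h_i<1\}}Q_if_i\;d\lambda\;\geq\;
\int f_i\,\left(Q_i1_{\Pi^{-1}J_{i+1}}-Q_ih_i\right)d\lambda\;\geq\;\frac{c_0}2\,w_i\;.
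$$
By ($\beta$), the other two conditions that define $\Omega_{i+1}$ remove from this integral at most
$$
M\left(\frac{2tr}\vartheta+L^4\mes{\mathcal B}\right)\;\leq\;
Cs^2tL^5\ell^{-\sigma}+N^{-2}\;\leq\;\ell^{-\sigma/2}\;.
$$
Here we used $s^2tL^5\leq s^3\leq C\ell^{\sigma/4}$. Hence
$w_{i+1}\geq(c_0/2)w_i-\ell^{-\sigma/2}$, and (\ref{steps}) yields by induction
$w_i\geq(c_0/4)^i$. In particular
$$
\mes\Pi\,\Omega_\nu\;\geq\;\frac{w_\nu}{ML^4}\;\geq\;N^{-3}\;.
$$
On this subset of $J_\nu$ the spectra of $U_\Lambda$ and $U_{\Lambda'}$ are within $e^{-t}$. Now
(a) follows from (P3), as there are at most $N^2$ pairs to choose from. $\Box$

\subsubsection{Exceptional Sites.}

\noindent Let $j_1=\mu_0/\delta(1)$, $B=B_0\,\epsilon^{-j_1}$, and $W=\lceil L^B\rceil$. Call
$n\in[-N,N]$ {\it exceptional} if it is the left end of an interval $I$, with
$L^{B_0}\leq|I|\leq W$, that is coupled with a disjoint translate $I+k$, $|k|\leq W$, on a subset of
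$[0,\mu_0]$ of measure at least $e^{-L^2}$. Let $Y$ consist of the exceptional sites and of the site
$\lfloor-\beta\rfloor$. Owing to this last site, two disjoint subintervals of equal length of an
interval that avoids $Y$ are always separated.

\begin{lemma}
\label{few}
$|Y|\leq W^{C_1}$, where $C_1$ is an absolute constant.
\end{lemma}
{\it Proof:} fix $t=|I|$ and $k$; there are at most $3W^2$ choices. After translation by $-n$, the
pair becomes $[0,t-1]$, $[k,k+t-1]$, with $y$ equal to $y_n=\tau(\beta+n)$. Let $\mathcal S$ be
given by Lemma \ref{sa} for this pair, with $R=2W$.

At fixed $\mu$ the eigenphases of both boxes can be chosen analytic in $y$ \cite{Ka66}. Since
$\partial_yU_I=-i\hat nU_I$, the derivative of an eigenphase is minus the mean of $\hat n$ in an
eigenvector. The boxes are disjoint, so each of the $t^2$ differences is monotone, with a derivative
of modulus between $1$ and $2W$. By Lemma \ref{sa}(i) and Fubini's theorem, $\mathcal S$ has area at
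most $CW^3e^{-L^4/2}$.

If $n$ is exceptional through this pair, then by Lemma \ref{sa}(ii) the section at $y_n$ contains
an interval of length $e^{-L^2}R^{-C_0}$. The set of $y$ with this property has measure at most
$e^{-L^3}$, and it consists of at most $R^{C_0}$ intervals. By (\ref{dio}), each of them contains
$y_n$ for at most one $n\in[-N,N]$. $\Box$

\begin{lemma}
\label{free}
A separated pair of length $W$ which avoids $Y$ is coupled only on a subset of $[0,\mu_0]$ of
measure less than $e^{-L^2/2}$.
\end{lemma}
{\it Proof:} otherwise apply Lemma \ref{prop} repeatedly, with $K=1$, $Z=Z'=\emptyset$, and
$j=j_1,j_1-1,\ldots,1$. By the choice of $B$ all lengths stay above $L^{B_0}$, and all measures stay
above $e^{-L^2/2}N^{-8j_1}\geq e^{-L^2}$. Alternative (b) never occurs, because it would make the
left end of $I_1$ exceptional. So (a) occurs every time. The pairs remain separated, and the last
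one contradicts Lemma \ref{zero}. $\Box$

\subsubsection{Descent.}

\noindent The constants $\epsilon,B,C_1$ do not depend on $K$. Fix $K\geq2$ so large that
\begin{equation}
\label{K}
\log K\;\geq\;8\,C_1B\log(1/\epsilon)\;,
\end{equation}
and let $\delta=\delta(K)$. The {\it weight} of an interval is $w(I)=|Y\cap I|$.

Suppose that Theorem \ref{sep} fails for a large $N$. Then a separated pair $\Lambda,\Lambda'$ of
length $\ell\in[N^a,N]$ is coupled on a subset of $[0,j\delta]$, $j=\mu_0/\delta$, of measure at
least $\zeta=\exp(-L^{3/2})$. We describe a move which replaces it by another separated pair, of
length $t=\lceil\ell^\epsilon\rceil$, and replaces $\zeta$ by $\zeta N^{-8}$.

Call an interval $I\subset\Lambda$ of length $t$ {\it heavy} if $w(I)>w(\Lambda)/K$. A maximal
disjoint family of heavy intervals has fewer than $K$ members. Let $Z$ consist of one site from
each member; then every heavy interval is within distance $t$ of $Z$. Define $Z'$ in the same way,
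and apply Lemma \ref{prop}. There are three cases.
\begin{enumerate}
\item Alternative (a) holds. If $j\geq2$, pass to the pair $I,I'$ and replace $j$ by $j-1$. Neither
weight increases. If $j=1$, stop.
\item Alternative (b) holds and $w(\Lambda)>0$. Pass to the pair $I_1,I'$ and keep $j$. As $I_1$ is
not heavy, $w(I_1)\leq w(\Lambda)/K$, while $w(I')\leq w(\Lambda')$.
\item Alternative (b) holds and $w(\Lambda)=0$. Stop.
\end{enumerate}
Case 1 occurs at most $\mu_0/\delta$ times. The two weights are integers not larger than $|Y|$, so
Case 2 occurs at most $2+2\log|Y|/\log K$ times. By Lemma \ref{few},
$\log|Y|\leq2C_1B\log L$. In view of (\ref{K}), the total number $k$ of applications of Lemma
\ref{prop} satisfies
$$
k\;\leq\;\frac{\mu_0}\delta+3+\frac{\log L}{2\log(1/\epsilon)}\;.
$$
So $\epsilon^k\geq c_KL^{-1/2}$, with $c_K>0$ independent of $N$. All lengths which occur are
therefore at least $\exp(a\,c_KL^{1/2})$, which for large $N$ exceeds $W^{2/\sigma}$. All measures
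are at least $\exp(-L^{3/2})N^{-8k}\geq e^{-L^2/3}$. Thus the hypotheses of Lemma \ref{prop} hold at
every move, and the process stops.

If it stops in Case 1, a separated pair of length $t$ is coupled on a subset of $[0,t^{-B_1}]$ of
measure at least $e^{-L^2/3}$. This contradicts Lemma \ref{zero}.

If it stops in Case 3, then $I_1,I_2$ form a separated pair which avoids $Y$ and is coupled on a set
of measure at least $e^{-L^2/3}$. Since $2\exp(-t^\sigma)\leq e^{-W}$, (P3) and the pigeonhole
principle give a separated pair of length $W$ which avoids $Y$ and is coupled on a set of measure at
least $e^{-L^2/3}N^{-2}\geq e^{-L^2/2}$. This contradicts Lemma \ref{free}, and Theorem \ref{sep} is
proven. $\Box$

\end{document}
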